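\documentclass{amsart}
\usepackage{amssymb,amsmath}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\vv}{\mathfrak{v}}
\newcommand{\so}{\mathfrak{so}(3,1)}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\tM}{\widetilde M}
\newcommand{\tF}{\widetilde F}
\newcommand{\rhogeo}{\rho_{\rm geo}}
\DeclareMathOperator{\lk}{lk}
\DeclareMathOperator{\Ad}{Ad}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
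\numberwithin{equation}{section}

\begin{document}

\title[Finite Volume Properly Convex Deformations]{Finite Volume Properly Convex Deformations of Cusped Hyperbolic 3-Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the complete structure on every orientable cusped hyperbolic $3$-manifold lies on an unbounded curve of finite volume properly convex projective structures. We also show that every such manifold has a finite cover with arbitrarily small finite volume deformations that are properly, but not strictly, convex.
\end{abstract}

\maketitle

\section{Introduction}

Throughout, $M$ is a \emph{cusped manifold}: a compact connected orientable $3$-manifold, bounded by $k=k(M)\geq1$ tori, whose interior has a complete hyperbolic metric of finite volume. Write $\Gamma=\pi_1M$ and $G={\rm PGL}_4(\R)$. By Mostow--Prasad rigidity the hyperbolic metric is unique, and the Klein model turns it into a properly convex projective structure with holonomy $\rhogeo:\Gamma\to G$. A properly convex manifold carries a natural measure, the Busemann volume. One can therefore ask whether rigidity persists among properly convex structures of finite volume.

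Ballas \cite{Ballas15} showed that it fails for the figure-eight knot complement. He proved that an explicit family $\rho_s$ through $\rhogeo$ consists, for small $s$, of holonomies of finite volume properly convex structures, which are not strictly convex for $s\neq0$. Ballas and Long \cite{BallasLong} extended this to all $s\in\R$. Manifolds that contain an embedded totally geodesic surface have finite volume deformations obtained by bending \cite{Marquis,BallasMarquis}.

The most general earlier results assume the vanishing of
$$m=m(M):=\dim\ker\big(H^1(M;\mathfrak{sl}_4\R)\to H^1(\partial M;\mathfrak{sl}_4\R)\big),$$
where the coefficients are twisted by $\rhogeo$. This is the \emph{infinitesimal rigidity rel boundary} of Heusener and Porti \cite{HP}, and it fails for infinitely many $M$. When $m=0$, Ballas, Danciger and Lee \cite{BDL} construct deformations whose ends are generalized cusps of type 3, and Ballas \cite{Ballas21} constructs deformations whose ends have type 1 or 2. However, only types 0 and 1 have finite volume \cite{BCL}, and in \cite{Ballas21} type 1 is ensured by assuming in addition an orientation reversing symmetry. Our main theorem needs no surface, no symmetry and no cohomological hypothesis.

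\begin{theorem}\label{t:main}
Let $M$ be any cusped manifold. There is a continuous family $\rho_s:\Gamma\to G$, $s\in\R$, of pairwise non-conjugate representations such that $\rho_0=\rhogeo$ and every $\rho_s$ is the holonomy of a finite volume properly convex projective structure on $M$. The family is unbounded: if $|s_j|\to\infty$, then no sequence of conjugates of the $\rho_{s_j}$ converges.
\end{theorem}

The statement is false for closed manifolds \cite{CLThist} and for non-orientable ones (Remark \ref{r:three}). Near $\rhogeo$ we can also estimate the dimension of the deformation space and the number of ends that change type.

\begin{theorem}\label{t:local}
Let $M$ be any cusped manifold. The conjugacy class of $\rhogeo$ is in the closure of a manifold of dimension at least $k$ that consists of conjugacy classes of holonomies of finite volume properly convex structures on $M$, each with at least $k-m$ ends of type 1. If $m<k$, then there is a path $\rho_s$, $s\in(-\varepsilon,\varepsilon)$, of pairwise non-conjugate holonomies of finite volume properly convex structures such that $\rho_0=\rhogeo$ and the structure is strictly convex only for $s=0$.
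\end{theorem}

The inequality $m<k$ always holds in a finite cover, with room to spare.

\begin{theorem}\label{t:covers}
Every cusped manifold has a sequence of finite covers $M_n$ such that $k(M_n)\to\infty$ and $m(M_n)$ is bounded.
\end{theorem}

\begin{corollary}\label{c:virtual}
Every cusped manifold has a finite cover whose hyperbolic structure lies on a curve of finite volume properly convex structures, all others of which fail to be strictly convex.
\end{corollary}

Thus the existence statement of \cite{Ballas15} holds for every cusped manifold, and its statement about strict convexity holds virtually. When $m\geq k$ we do not decide whether $M$ itself has a finite volume structure that is not strictly convex.

As in \cite{BDL,Ballas21}, we look for representations whose peripheral restrictions lie in a model family, and obtain convexity from the work of Cooper, Long and Tillmann \cite{CLT18,CT1,CT2}. Our model consists of the cusp groups of \cite{Ballas15}, with the direction of dilation left free. The new point is that transversality can be replaced by parity. Projective duality fixes $\rhogeo$, and it makes the obstruction to deforming an odd map $\R^{2k+m}\to\R^{k+m}$, to which the Borsuk--Ulam theorem applies. Globally, duality has just one fixed point, and a theorem of Conner and Floyd then forces the deformation space to be non-compact. The use of such arguments for odd equations is classical in bifurcation theory. Theorem \ref{t:covers} is proved by different means. We express the relevant homology through a twisted Seifert matrix, and use a pseudo-Anosov flow to raise its rank.

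Section \ref{s:background} collects the results we quote, and Section \ref{s:cusps} describes the model cusps. Theorems \ref{t:main} and \ref{t:local} are proved in Section \ref{s:deform}. Section \ref{s:linking} studies linking numbers in fibered manifolds, and Section \ref{s:covers} proves Theorem \ref{t:covers}.

\section{Background}\label{s:background}

\subsection{Convex Projective Manifolds}

An open set $\Omega\subset\RP^3$ is \emph{properly convex} if it is bounded and convex in some affine patch, and \emph{strictly convex} if moreover $\partial\Omega$ contains no segment. A properly convex structure on $M$ identifies its interior with $\Omega/\rho(\Gamma)$, where the \emph{holonomy} $\rho:\Gamma\to G$ is discrete and faithful. The Busemann volume is the Hausdorff measure of the Hilbert metric. An end is a \emph{generalized cusp} if it has a properly convex neighborhood $T^2\times[0,\infty)$ with strictly convex boundary.

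\begin{theorem}[{\cite[Thm 0.2]{CLT18}, \cite[Thm 0.2]{CT1}, \cite[Thms 0.2, 0.3]{CT2}}]\label{t:clopen}
Among the representations $\Gamma\to G$ under which all peripheral elements have real eigenvalues, the holonomies of properly convex structures on $M$ form an open and closed subset. The ends of a properly convex structure on $M$ are generalized cusps, and its holonomy is irreducible.
\end{theorem}

Applying the last statement to finite covers shows that the holonomy is \emph{strongly irreducible}: it remains irreducible on subgroups of finite index.

\begin{theorem}[{\cite[Thms 0.1, 0.6]{BCL}}]\label{t:types}
If the holonomy of a $3$-dimensional generalized cusp has positive eigenvalues, then it is a lattice in a translation group of some type $j\in\{0,1,2,3\}$, which has $j+1$ distinct weights. The groups of types 0 and 1 are conjugate to the groups $\exp X_\ell(\R^2)$ of Section \ref{s:cusps}, with $\ell=0$ and $\ell\neq0$ respectively. Such an end has finite Busemann volume if and only if $j\leq1$.
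\end{theorem}

All ends of a strictly convex manifold of finite volume have type 0 \cite[Thms 0.4, 0.5]{CLT15}.

\subsection{Duality and Twisted Cohomology}

Let $J$ be the matrix of the form $x_2^2+x_3^2-2x_1x_4$. \emph{Duality} is the involution $\sigma(A)=J(A^T)^{-1}J$ of $G$. Its fixed subgroup is ${\rm PO}(3,1)$, and it splits $\g=\mathfrak{sl}_4\R$ into the $+1$-eigenspace $\so$ and the $-1$-eigenspace $\vv$. The action of $\rhogeo(\Gamma)$ on $\vv\otimes\C$ is irreducible and preserves the trace form $\langle\cdot,\cdot\rangle$.

We use the following standard facts; see \cite{HP}. For a boundary torus $T$, the spaces $H^0(T;\vv)$, $H^1(T;\vv)$ and $H^1(T;\so)$ have dimensions $1$, $2$ and $4$. With coefficients in either summand, the image of $H^1(M)$ in $H^1(\partial M)$ is Lagrangian for the cup product. Finally, a class in $H^1(M;\so)$ that vanishes on every cyclic peripheral subgroup is zero \cite{Garland}. Hence the kernel that defines $m$ lies in $H^1(M;\vv)$. Poincar\'e duality and $\chi(M)=0$ now give
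\begin{equation}\label{e:dims}
\begin{gathered}
\dim H^2(M,\partial M;\so)=2k,\\
\dim H^2(M,\partial M;\vv)=\dim H^1(M;\vv)=\dim H_2(M;\vv)=k+m.
\end{gathered}
\end{equation}

\section{Finite Volume Cusps and Representations of $\Z^2$}\label{s:cusps}

For $\ell,v\in\R^2=\C$ define, in blocks of sizes $1,2,1$,
$$X_\ell(v)=\begin{pmatrix}0&v^T&0\\0&(\ell\cdot v)\,\ell\ell^T&v\\0&0&0\end{pmatrix},\qquad
N=\begin{pmatrix}0&0&1\\0&0&0\\0&0&0\end{pmatrix}.$$
For $\ell=(t^{1/3},0)$ the matrices $X_\ell(v)$ form the Lie algebra $\mathfrak L_t$ of \cite{Ballas15}, and the general case is obtained by a rotation. We have $NX_\ell(v)=X_\ell(v)N=0$ and
\begin{equation}\label{e:product}
X_\ell(v)X_\ell(w)=(v\cdot w)N+(\ell\cdot v)(\ell\cdot w)X_\ell(\ell).
\end{equation}
So $I$, $N$ and $X_\ell(\R^2)$ span a commutative algebra with real eigenvalues. It has $e_4$ as a cyclic vector. It is therefore its own centralizer, and its units act transitively on the cyclic vectors. In coordinates $(x_1,w,x_4)$ its invariant planes are $x_4=0$ and $x_4+|\ell|^2(\ell\cdot w)=0$, and the cyclic vectors are those on neither plane. The group $Z_\ell=\{\exp(X_\ell(v)+tN)\}\cong\R^3$ acts simply transitively on the component
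$$U_\ell=\{[x_1:w:1]\mid 1+|\ell|^2(\ell\cdot w)>0\}$$
of the complement of these planes.

For $\tau$ in the upper half plane $\HH^2$, put $v_\tau(p,q)=p+q\tau$ and define
$$\theta_{\tau,\ell}:\Z^2\to G,\qquad\theta_{\tau,\ell}(\gamma)=\exp X_\ell(v_\tau(\gamma)).$$
After conjugating by a similarity of $\R^2$, every marked lattice in a group of type 0 or 1 has this form. The property that drives our argument is
\begin{equation}\label{e:dual}
\sigma\exp(X_\ell(v)+tN)=\exp(X_{-\ell}(v)-tN),\qquad\text{so}\qquad\sigma\theta_{\tau,\ell}=\theta_{\tau,-\ell}.
\end{equation}

\begin{lemma}\label{l:normal}
The map $(g,\tau,\ell)\mapsto(g\theta_{\tau,\ell}g^{-1},g[e_4])$ is a homeomorphism from $G\times\HH^2\times\R^2$ onto its image.
\end{lemma}

\begin{proof}
We recover the parameters continuously. Lift $g\theta_{\tau,\ell}(\gamma)g^{-1}$ to the matrix that has $1$ as an eigenvalue of multiplicity at least three. Its logarithm is $Y(\gamma)=gX_\ell(v_\tau(\gamma))g^{-1}$. Let $e$ span $g[e_4]$, and let $\gamma_1,\gamma_2$ be the standard generators. By \eqref{e:product}, the vectors $e$, $Y(\gamma_1)e$, $Y(\gamma_2)e$, $Y(\gamma_1)^2e$ form a basis in which the last coordinate of $Y(\gamma)^2e$ is $|v_\tau(\gamma)|^2$. This gives $\tau$. The traces $|\ell|^2(\ell\cdot v_\tau(\gamma))$ of the $Y(\gamma)$ then give $\ell$, and the basis gives $g$.
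\end{proof}

Let $c(\ell):\R^2\to\vv$ be the trace-free part of $X_\ell-X_0$. It is a homogeneous cubic function of $\ell$. Let $\cC$ be the linear span of all $c(\ell)$. For $c\in\cC$, the derivative at $t=0$ of $\exp((X_0+tc)\circ v_\tau)$ is a cocycle, because this is so for each $c(\ell)$. Denote its class by $[c]\in H^1(\Z^2;\vv)$.

\begin{lemma}\label{l:classes}
\begin{enumerate}
\item There is a real linear identification $H^1(\Z^2;\vv)\cong\C$ under which $[c(\ell)]=\ell^3$.
\item Varying $\tau$ in $\theta_{\tau,0}$ gives an injection $\C\to H^1(\Z^2;\so)$. Its image vanishes on every cyclic subgroup.
\end{enumerate}
\end{lemma}

\begin{proof}
The exponential map is an equivariant local diffeomorphism at nilpotent matrices. So if $[c]=0$, there is $Y\in\g$ with $c(v)=[Y,X_0(v)]$ for all $v$. The third row and column of $X_0(1)$ vanish, as do the second row and column of $X_0(i)$. Hence the entries $c(1)_{33}$ and $c(i)_{22}$ vanish whenever $[c]=0$. For $c=c(\ell)$ these entries are $-\frac14{\rm Re}\,\ell^3$ and $\frac14{\rm Im}\,\ell^3$. As $H^1(\Z^2;\vv)$ has dimension two, (1) follows.

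An element of $\so$ that commutes with $X_0(1)$ also commutes with $X_0(\tau)$, which gives the injectivity in (2). The last claim holds because the similarities act transitively on non-zero translations.
\end{proof}

\section{Deforming the Hyperbolic Structure}\label{s:deform}

\subsection{Flat Connections}

Triangulate $M$ and order its vertices. Call a simplex \emph{interior} if it is not contained in $\partial M$. A \emph{connection} labels each oriented edge $ab$ by $A_{ab}=A_{ba}^{-1}\in G$. It is \emph{flat} if $F_{abc}=A_{ab}A_{bc}A_{ca}$ is trivial for every triangle. On each boundary torus $T_i$ fix a $\Z^2$-valued simplicial cocycle $\gamma_{ab}$ that identifies $\Delta_i=\pi_1T_i$ with $\Z^2$.

Let $\cA$ be the manifold of connections with labels $\theta_{\tau_i,\ell_i}(\gamma_{ab})$ on each $T_i$ and arbitrary labels on the interior edges. It is parameterized by $(\HH^2\times\R^2)^k$ and one copy of $G$ for each interior edge. Let $\cG$ be the product of $(\R^3)^k$ with one copy of $G$ for each interior vertex. It acts on $\cA$ by gauge transformations $A_{ab}\mapsto g_aA_{ab}g_b^{-1}$, where $(v,t)$ in the $i$th copy of $\R^3$ acts by $\exp(X_{\ell_i}(v)+tN)$ at all vertices of $T_i$.

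A flat connection in $\cA$ determines a holonomy $\rho:\Gamma\to G$ and elements $g_i\in G$ with $\rho|_{\Delta_i}=g_i\theta_{\tau_i,\ell_i}g_i^{-1}$. Its $\cG$-orbit records exactly the tuple $(\rho,g_1Z_{\ell_1},\dots,g_kZ_{\ell_k})$, up to the action of $G$.

Let $\cA^*$ be the open set of connections whose holonomy along the $1$-skeleton is absolutely irreducible and has trivial centralizer in $G$. Conjugation is proper on absolutely irreducible representations \cite{JM}, so $\cG$ acts freely and properly on $\cA^*$. Thus $\cX=\cA^*/\cG$ is an analytic manifold, and by \eqref{e:dual} duality acts on it. The hyperbolic structure gives a flat connection $A^0$ with labels in ${\rm PO}(3,1)$, and so a fixed point $x_0\in\cX$. Let $\cZ$ be the component of the flat locus in $\cX$ that contains $x_0$. It is a $\sigma$-invariant analytic set.

\begin{proposition}\label{p:Z}
\begin{enumerate}
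\item The holonomy of each point of $\cZ$ is that of a finite volume properly convex structure on $M$, whose $i$th end has type 1 exactly when $\ell_i\neq0$.
\item Distinct points of $\cZ$ have non-conjugate holonomies. A sequence in $\cZ$ converges if its holonomies converge after conjugation.
\item The only point of $\cZ$ fixed by $\sigma$ is $x_0$.
\end{enumerate}
\end{proposition}

\begin{proof}
Part (1) follows from Theorems \ref{t:clopen} and \ref{t:types}.

For (2), consider any flat connection in $\cA$ whose holonomy $\rho$ comes from a properly convex structure $\Omega/\rho(\Gamma)$. The commutant of a finite index subgroup of $\rho(\Gamma)$ is a division algebra. It centralizes a cusp group, so it has real eigenvalues and equals $\R$. Hence the connection lies in $\cA^*$.

Next, $\Omega$ misses each $\rho(\Delta_i)$-invariant plane. Otherwise the intersection would cover a properly convex torus, so it would be a triangle, and $\Delta_i$ would be virtually diagonalizable on the plane. This is impossible because $X_\ell(v)$ is nilpotent of rank two when $v\neq0$ and $\ell\cdot v=0$.

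By \cite[Prop 3.1]{Benoist}, some $\rho(\gamma)$ is proximal. By strong irreducibility we may conjugate $\gamma$ in $\Gamma$ so that its attracting fixed point $p(\rho)\in\overline\Omega$ is on none of these finitely many planes. Then $\Omega\subset g_iU_{\ell_i}$ if and only if $p(\rho)\in g_iU_{\ell_i}$. The same $\gamma$ works for nearby holonomies, so this condition is locally constant on $\cZ$. It holds at $x_0$, and hence everywhere on $\cZ$. For a point of $\cZ$ we can therefore choose $g_i$ in its coset with $g_i[e_4]=p(\rho)$. By Lemma \ref{l:normal}, the point is determined by $\rho$.

Suppose that holonomies $\rho_j$ of points of $\cZ$ converge to $\rho$. By Theorem \ref{t:clopen}, $\rho$ is the holonomy of a properly convex structure. Each $\rho|_{\Delta_i}$ has positive eigenvalues and at most two weights, so it is conjugate to some $\theta_{\tau,\ell}$. Choose $\gamma$ for $\rho$ as above. The pairs $(\rho_j|_{\Delta_i},p(\rho_j))$ converge within the image of the map in Lemma \ref{l:normal}, so the points converge.

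For (3), let $\sigma A=g\cdot A$ with $g\in\cG$. Then $\ell=0$ by \eqref{e:dual}, and $\sigma(g)g=1$ because the action is free. So $g$ acts at a base vertex on $T_1$ by an element $\exp(tN)$. Conjugating the holonomy by $\exp(tN/2)$ gives a $\sigma$-invariant representation, that is, a discrete faithful representation into ${\rm PO}(3,1)$. By Mostow--Prasad rigidity it is conjugate to $\rhogeo$, and (2) applies.
\end{proof}

Let $C^j$ be the space of $\g$-valued functions on the interior $j$-simplices. For a nearly flat $A\in\cA$, define its curvature $\Psi(A)\in C^2$ by $\Psi_{abc}=\log F_{abc}$, and define $\delta_A:C^2\to C^3$ by
$$(\delta_A\psi)_{0123}=\Ad(A_{01})\psi_{123}-\psi_{023}+\psi_{013}-\psi_{012}.$$
If $A$ is flat, this is the coboundary of the complex computing $H^*(M,\partial M;\g)$. Boundary triangles are always flat, and $F_{012}F_{023}=A_{01}F_{123}A_{01}^{-1}F_{013}$. Hence, locally uniformly in $A$,
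\begin{equation}\label{e:bianchi}
\delta_A\Psi(A)=O(|\Psi(A)|^2).
\end{equation}
Consequently, near a flat connection $A'$, the curvature vanishes as soon as it lies in a given complement of $\ker\delta_{A'}$, or in a subspace close to that complement.

\subsection{The Local Picture}

Let $\delta$ be the coboundary twisted by $A^0$, and let $Z^j\subset C^j$ be the cocycles. Write interior labels as $\exp(w_{ab})A^0_{ab}$ with $w\in C^1$. The Lie algebra of the group $Z_0$ is $H^0(T_i;\g)$. So the tangent space $B$ of the $\cG$-orbit of $A^0$ consists of the elements of $Z^1$ that are coboundaries of absolute $0$-cochains. Choose $\sigma$-invariant splittings $Z^1=B\oplus K$ and $C^1=Z^1\oplus Y$. Then $K$ is isomorphic to the kernel defining $m$, and $\sigma=-1$ on $K$. Taking $w=u+y$ with $u\in K$ and $y\in Y$, we obtain coordinates $(\tau,\ell,u,y)$ on $\cX$ near $x_0$.

Let $\partial:H^1(\partial M;\g)\to H^2(M,\partial M;\g)$ be the connecting map.

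\begin{lemma}\label{l:kuranishi}
There is an odd analytic germ $\kappa:\cC^k\times K\to H^2(M,\partial M;\vv)$, with derivative $(c,u)\mapsto\partial[c]$ at the origin, such that $(\ell,u)$ identifies the germ of $\cZ$ at $x_0$ with
$$\{(\ell,u)\in\R^{2k}\times K\mid\kappa(c(\ell),u)=0\}.$$
\end{lemma}

\begin{proof}
Allow the labels $\exp((X_0+c_i)(v_{\tau_i}(\gamma_{ab})))$ on $T_i$, for arbitrary small $c\in\cC^k$. The curvature of the interior triangles is an analytic function $\Psi(\tau,c,u,y)$, and
$$\Psi(\tau,-c,-u,\sigma y)=\sigma\Psi(\tau,c,u,y).$$
Its derivative at $A^0$ is $\delta(\dot y+\iota\dot\tau+\iota\dot c)$, where $\iota\dot\tau$ and $\iota\dot c$ are the boundary cocycles of Lemma \ref{l:classes}, extended by zero.

By Lemma \ref{l:classes}(2) and Garland's theorem, $\partial[\iota\dot\tau]\neq0$ if $\dot\tau\neq0$. By \eqref{e:dims} these classes fill $H^2(M,\partial M;\so)$. So $(\dot\tau,\dot y)\mapsto\delta(\dot y+\iota\dot\tau)$ is injective, and its image $P$ has a complement $\cO\cong H^2(M,\partial M;\vv)$ in $Z^2$ on which $\sigma=-1$. Fix a $\sigma$-invariant complement of $Z^2=P\oplus\cO$ in $C^2$.

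By the implicit function theorem, the vanishing of the $P$-component of $\Psi$ determines $(\tau,y)$ as an analytic function of $(c,u)$. By uniqueness this function is equivariant. Let $\kappa(c,u)$ be the resulting $\cO$-component of $\Psi$. It is odd and has the stated derivative. When $c=c(\ell)$, \eqref{e:bianchi} shows that the connection is flat if and only if $\kappa=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:local}]
The map $(\ell,u)\mapsto\kappa(c(\ell),u)$ is an odd analytic map from a ball in $\R^{2k+m}$ to $\R^{k+m}$. Suppose that its zero set has dimension less than $k$ near $0$. Then a generic linear subspace of dimension $k+m+1$ contains only countably many small zeros, so some small sphere about $0$ in that subspace contains none. This contradicts the Borsuk--Ulam theorem.

Stratify $\cZ$ near $x_0$ by finitely many semianalytic manifolds, on each of which every $\ell_i$ vanishes either identically or nowhere \cite{BM}. Some stratum $S$ of dimension $d\geq k$ has $x_0$ in its closure. Let $I$ be the set of $i$ with $\ell_i=0$ on $S$. We show that $|I|\leq m$.

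The map $(\ell,u)\mapsto(c(\ell),u)$ immerses $S$ in $\kappa^{-1}(0)$. Along a sequence tending to $x_0$, the tangent spaces of this immersion converge to a $d$-plane $\Pi\subset\ker d\kappa_0$. We may assume that $\ell_i/|\ell_i|\to\hat\ell_i$ for $i\notin I$. The $i$th component of a vector of $\Pi$ is zero if $i\in I$, and lies in the image of $dc_{\hat\ell_i}$ otherwise. As $\ell\mapsto\ell^3$ is an immersion at $\hat\ell_i$, Lemma \ref{l:classes}(1) shows that $(c,u)\mapsto([c],u)$ is injective on $\Pi$.

The classes $[c]$ that occur lie in the Lagrangian $\ker\partial\subset H^1(\partial M;\vv)$. They thus form an isotropic subspace of $\bigoplus_{i\notin I}H^1(T_i;\vv)$, which has dimension at most $k-|I|$. Therefore
$$k\leq d\leq k-|I|+m.$$
With Proposition \ref{p:Z} this proves the first statement.

If $m<k$, no point of $S$ gives a strictly convex structure. By the curve selection lemma there is an embedded arc in $\cZ/\sigma$ that starts at $x_0$ and otherwise lies in the image of $S$. Its preimage in $\cZ$ is the required path.
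\end{proof}

\begin{remark}\label{r:three}
If $k=1$ and $m=0$, the equation of $\cZ$ is ${\rm Re}(\alpha\ell^3)+O(|\ell|^9)=0$ for some $\alpha\neq0$. So $\cZ$ consists near $x_0$ of exactly three curves, whose directions $\ell$ differ by $\pi/3$. For the figure-eight knot, the curve of \cite{Ballas15} has $\ell$ perpendicular to the meridian, so none of the three is tangent to the meridian. A finite volume deformation of the Gieseking manifold would lift to a path in $\cZ$ with $\ell$ parallel to the meridian, because the deck transformation reverses the longitude. Hence the Gieseking manifold has no such deformation.
\end{remark}

\subsection{The Global Picture}

\begin{proposition}\label{p:noncompact}
The space $\cZ$ is not compact.
\end{proposition}

\begin{proof}
Let gauge transformations act on $C^j$ through their value at the first vertex of each simplex. This makes $C^2$ and $C^3$ into $\sigma$-equivariant vector bundles over $\cX$, and $\delta_A$ into a bundle map. Along $\cZ$ this map is onto, because $H^3(M,\partial M;\g)\cong H^0(M;\g)^*=0$. So its kernel $\mathcal E$ is a vector bundle near $\cZ$. Let $\psi$ be the orthogonal projection of $\Psi$ to $\mathcal E$, for a $\sigma$-invariant metric. By \eqref{e:bianchi}, the zero set of $\psi$ in some neighborhood of $\cZ$ is exactly $\cZ$. Moreover
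\begin{align*}
\dim\cX-\operatorname{rank}\mathcal E&=(4k+\dim C^1)-(3k+\dim C^0)-(\dim C^2-\dim C^3)\\
&=k-15\chi(M,\partial M)=k.
\end{align*}
Since $c(\ell)$ is cubic, the derivative of $\psi$ at $x_0$ has kernel $\R^{2k}\times K$ and cokernel $\cO$. On both, $\sigma=-1$.

Suppose that $\cZ$ is compact. In an equivariant trivialization near $x_0$, add to $\psi$ a small linear surjection $\R^{2k}\times K\to\cO$, multiplied by an invariant bump function. This makes $x_0$ a transverse zero. It does not change $\psi$ on the fixed set of $\sigma$, so by Proposition \ref{p:Z}(3), $x_0$ is still the only fixed zero. The non-transverse zeros now form a compact subset of the region where $\sigma$ acts freely, and a further small equivariant perturbation there makes $\psi$ transverse.

The zero set is then a closed $k$-manifold with a smooth involution that has exactly one fixed point. This is impossible \cite{CF}. Indeed, deleting a ball about the fixed point and passing to the quotient would show that $\RP^{k-1}$ bounds a compact manifold over which its double cover extends. But the class $w\in H^1(\RP^{k-1};\Z/2)$ of that cover has $w^{k-1}[\RP^{k-1}]\neq0$.
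\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}]
The space $\cZ/\sigma$ is a connected, locally finite, non-compact polyhedron. So it contains a properly embedded ray starting at $x_0$. By Proposition \ref{p:Z}(3), the preimage of this ray is a properly embedded line in $\cZ$ through $x_0$. Lift it to a path in $\cA^*$ through $A^0$ and take holonomies. Parts (1) and (2) of Proposition \ref{p:Z} give the theorem.
\end{proof}

\section{Linking Numbers in Fibered Manifolds}\label{s:linking}

In this section $M$ fibers over the circle, and $\omega:\Gamma\to\Z$ is the class of the fibration. We identify $\Gamma$ with $\rhogeo(\Gamma)$.

\subsection{The Suspension Flow}

The monodromy is pseudo-Anosov; see \cite{FLP} for the facts about such maps that we use. Let $\tF$ be the universal cover of the interior of the fiber, with its singular flat structure. The interior of $\tM$ is $\tF\times\R$, and we call the second coordinate the \emph{height}. An element $g\in\Gamma$ acts by $(p,t)\mapsto(gp,t+\omega(g))$. On $\tF$ it multiplies vertical lengths by $\Lambda^{\omega(g)}$ and horizontal lengths by $\Lambda^{-\omega(g)}$, where $\Lambda>1$. A leaf is \emph{regular} if it does not run into a singular point or a puncture. The \emph{flow} raises the height at unit speed. After blowing up the punctures, it extends continuously to $\tM$.

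We also view $\tM$ as the complement of disjoint open horoballs in the ball model of $\HH^3$, with the center $o$ in $\tM$. The following is Floyd's estimate \cite{Floyd}, applied to flow lines.

\begin{lemma}\label{l:floyd}
There is a constant $C$ such that, for $n\geq1$, the parts of any flow line above height $n$ and below height $-n$ each have Euclidean diameter at most $C/n$. For each $\epsilon>0$, some compact subset of $\tM$ meets every flow segment or ray of Euclidean diameter at least $\epsilon$.
\end{lemma}

\begin{proof}
A point at hyperbolic distance $d$ from $o$ is joined to $o$ in $\tM$ by a path of length at most $2\sinh(d/2)$. So its height $t$ is $O(e^{d/2})$. Unit time flow segments have bounded hyperbolic diameter. The one starting at this point therefore has Euclidean diameter $O(e^{-d})=O(t^{-2})$, and summing gives the first claim. For the second, take $n>4C/\epsilon$. The part of the segment between heights $-n$ and $n$ has Euclidean diameter at least $\epsilon/2$ and bounded hyperbolic diameter, so it lies at bounded distance from $o$.
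\end{proof}

Each flow line thus has endpoints $e_\pm\in\partial\HH^3$, which vary continuously and equivariantly. A vertical segment keeps bounded diameter under the forward flow, so $e_+$ is constant on vertical leaves. A vertical prong at a puncture is preserved by a parabolic element, whose fixed point must be the value of $e_+$ on the prong. Hence $e_+$ factors through the $\R$-tree $\cT$ dual to the vertical foliation of $\tF$. The stabilizer in $\Gamma$ of a point of $\cT$ is trivial, or cyclic with $\omega\neq0$, or a peripheral subgroup.

A \emph{rectangle} is a closed flat rectangle in the non-singular part of $\tF$, with horizontal and vertical sides. We say that $R'$ \emph{crosses} $R$ if every full vertical segment of $R'$ contains a full vertical segment of $R$. This relation is transitive. Since the vertical foliation of the fiber is minimal, for any $R$ and $R'$ some translate $gR'$ crosses $R$. In particular $e_+$ is not constant on any horizontal segment, for it would then be constant on all rectangles, and $\Gamma$ would have a fixed point.

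\begin{lemma}\label{l:span}
Given rectangles $R,R'$ and non-zero $a,a'\in\vv\otimes\C$, there is $g\in\Gamma$ such that $gR'$ crosses $R$ and $\langle a,\Ad(g)a'\rangle\neq0$.
\end{lemma}

\begin{proof}
Fix $R'$ and $a'$. Let $V(R)\neq0$ be the span of the vectors $\Ad(g)a'$ for which $gR'$ crosses $R$. Then $V(gR)=\Ad(g)V(R)$, and $V(R_1)\subset V(R_2)$ if $R_1$ crosses $R_2$. So all $V(R)$ have the same dimension, and these inclusions are equalities. If $R_1\subset R_2$, the rectangle with the width of $R_1$ and the vertical extent of $R_2$ crosses both, so $V(R_1)=V(R_2)$. By connectedness, $V(R)$ is independent of $R$. It is therefore $\Gamma$-invariant, and equals $\vv\otimes\C$.
\end{proof}

\subsection{Escaping Leaves}

For $H\leq\Gamma$ write $M_H=\tM/H$. Call $H$ \emph{admissible} if it is geometrically finite, has infinite index, and all its maximal parabolic subgroups have rank two. Geometrically finite subgroups of $\Gamma$ are retracts of finite index subgroups, and in particular are separable \cite{Wise,CDW}.

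Fix an admissible $H$. A point of $\tM$, $\tF$ or $\cT$ is \emph{escaping} if its image under $e_+$ is not in the limit set of $H$. A set is escaping if all its points are.

\begin{lemma}\label{l:escape}
\begin{enumerate}
\item There is a compact set $Q_0\subset\tM$ such that each non-escaping flow line lies in $HQ_0$ from some time on. The escaping points form a dense open set.
\item Let $Q\subset\tM$ be compact, and let $D$ be a subset of the closed ball at positive Euclidean distance from $HQ$. For each $n$, there are only finitely many $h\in H$ with $\omega(h)\geq-n$ such that a forward flow ray from $hQ$ meets or ends in $D$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) As $H$ is admissible, there is $r$ such that every geodesic ray from a point of $\tM$ to the limit set of $H$ passes within $r$ of $Ho$. Indeed, the ray either meets the thick part of a neighborhood of the convex hull, or crosses a horosphere whose stabilizer in $H$ is cocompact. Translate the relevant point of $Ho$ to $o$ and apply Lemma \ref{l:floyd}. We find a compact subset of $M_H$ that meets the image of every non-escaping forward ray. Let $Q_1$ be a compact neighborhood of it.

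The non-escaping points form a closed set, so those in $Q_1$ return to the interior of $Q_1$ at a time in some fixed interval $[1,t_0]$. Flowing $Q_1$ for time up to $t_0$ gives the image of $Q_0$. By separability, $M_H$ covers a finite cover of $M$ onto which $Q_0$ does not surject. Points with dense forward orbit in that cover are dense, and they escape.

(2) By Lemma \ref{l:floyd} such rays meet a fixed compact set. Their initial heights are thus bounded above. If these heights are also bounded below, the initial points lie in a compact set.
\end{proof}

Let $\K=\C((z))$, with the $z$-adic topology, and let $V=\vv\otimes\K$. Given a subgroup $H$ and a character $\nu:H\to\C^*$, let $E$ and $E^*$ be the dual local systems on $M_H$ for which $h\in H$ acts on $V$ by
$$z^{-\omega(h)}\nu(h)\Ad(h)\qquad\text{and}\qquad z^{\omega(h)}\nu(h)^{-1}\Ad(h).$$
If $\omega(h)\neq0$, then $h-1$ is invertible in both actions. So an abelian subgroup on which $\omega\neq0$ has no homology with these coefficients.

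A $1$-chain in $M_H$ is a finite sum $b=\sum I\otimes a_I$ of paths in $\tM$ with coefficients in $V$, modulo $hI\otimes h\cdot a=I\otimes a$. We represent homology classes by \emph{staircase cycles}, in which each $I$ is a flow segment, or a horizontal or vertical segment at constant height on a regular leaf.

Let $H$ be admissible, and let $\xi$ be an escaping, oriented, regular vertical leaf that avoids the projections to $\tF$ of all translates of the vertices of $b$. Put
\begin{equation}\label{e:flux}
b(\xi)=\sum_{h\in H}\sum_I(hI\cdot\xi)\,h\cdot a_I\in V,
\end{equation}
where $hI\cdot\xi\in\{0,\pm1\}$ is the intersection number in $\tF$. For coefficients in $E$, this converges by Lemma \ref{l:escape}(2).

\begin{lemma}\label{l:flux}
If $b\neq0$ in $H_1(M_H;E)$, there is an escaping horizontal segment such that $b(\xi)\neq0$ for all but countably many vertical leaves $\xi$ that meet it.
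\end{lemma}

\begin{proof}
Let $\mathcal D$ be the kernel of the augmentation $\Z[\cT]\to\Z$. It is the group generated by oriented arcs of $\cT$, modulo subdivision. Projection to $\cT$ gives a map $H_1(M_H;E)\to\mathcal D\otimes_HV$. Its kernel is generated by the first homology of the stabilizers in $H$ of points of $\cT$. These are trivial, or abelian with $\omega\neq0$, so the map is injective.

Let $\mathcal D_0\subset\mathcal D\otimes_HV$ be spanned by the escaping horizontal segments, with arbitrary coefficients. We claim that the image of $b$ lies in $\mathcal D_0$.

Take a Markov partition for the monodromy with sides on non-regular leaves, and lift each of its members to $\tF$. The translates of these lifts by the elements with $\omega(g)=n$ tile $\tF$. We call them the \emph{tiles of level $n$}. A full horizontal segment of a tile $R$ determines an arc $I_R$ of $\cT$, and is a union of full horizontal segments of tiles of the next level. Call a tile $R$ of level $n$ \emph{central} if $R\times\{n\}$ meets $HQ_0$. There are finitely many $H$-orbits of central tiles.

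Cut a horizontal segment into pieces by the tiles of a given level. Cut each piece by the tiles of the next level, and so on, stopping at any piece that is escaping or whose tile is central. This process terminates. Otherwise a nested sequence of pieces would shrink to a non-escaping point, and its tiles of large level would be central by Lemma \ref{l:escape}(1).

Let $\mathcal M$ be the $\C[[z]]$-submodule of $(\mathcal D\otimes_HV)/\mathcal D_0$ generated by the elements $I_R\otimes z^{-n}a$, where $R$ is central of level $n$ and $a\in\vv\otimes\C$. Tiles in the same $H$-orbit give the same elements, so $\mathcal M$ is finitely generated. Applying the process to $I_R$, starting at level $n+1$, shows that $\mathcal M\subset z\mathcal M$. By Nakayama's lemma, $\mathcal M=0$.

The class of $b$ has a staircase representative with escaping vertices. Apply the process to its horizontal segments, starting at a level so large that the end pieces escape. Every resulting piece is escaping or is an arc $I_R$ with $R$ central. This proves the claim.

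So the image of $b$ is a finite sum $\sum I_j\otimes a_j$ over compact escaping arcs. The group $H$ acts freely and properly on its domain of discontinuity. Hence it acts freely on the escaping points of $\cT$, and only finitely many translates of these arcs meet any one of them. After subdividing and collecting terms, we may assume that distinct translates $hI_j$ share at most a point. Some $a_j$ is non-zero. Finally, each relation in $\mathcal D\otimes_HV$ preserves \eqref{e:flux} for all but countably many $\xi$. Thus $b(\xi)=\pm a_j$ for all but countably many $\xi$ in $I_j$.
\end{proof}

Reversing the flow gives the same statements for $E^*$, with $e_-$ in place of $e_+$ and the two foliations exchanged.

\subsection{Raising the Rank}

Let $b=\sum I\otimes a_I$ and $b^*=\sum J\otimes a^*_J$ be disjoint staircase cycles in $M_H$, with coefficients in $E$ and $E^*$. Here $H$ may be any subgroup. We assume general position: in $\tF$, no vertex of $b$ shares a leaf with a $\Gamma$-translate of a vertex of $b^*$. Let $\epsilon(I,J)$ be the intersection number of the projections of $I$ and $J$ to $\tF$ if $J$ is higher than $I$, and $0$ otherwise. Define
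\begin{equation}\label{e:lk}
\lk_H(b,b^*)=\sum_{h\in H}\sum_{I,J}\epsilon(I,hJ)\,\langle a_I,h\cdot a_J^*\rangle\in\K.
\end{equation}
For each $n$, only finitely many $h$ with $\omega(h)\leq n$ contribute, so the sum converges. It counts the intersections of $b^*$ with the forward flow of $b$. With a fixed sign,
\begin{equation}\label{e:bounds}
\lk_H(b,b^*)=\pm\,x\cdot b^*\qquad\text{whenever }b=\partial x.
\end{equation}
To see this, let $x_n$ be the image of $x$ under the flow for a generic time $n$. The trace of $b$ up to time $n$ is homologous to $\pm(x-x_n)$, and $x_n\cdot b^*\to0$ in $\K$.

\begin{proposition}\label{p:rank}
Let $H$ be admissible. Let $\mathcal B$ and $\mathcal B^*$ be the $\K$-spans of finitely many cycles as above, with coefficients in $E$ and $E^*$, whose segments lie in a compact set $Q\subset\tM$. Suppose that the left and right kernels of $\lk_H:\mathcal B\times\mathcal B^*\to\K$ contain cycles $b$ and $b^*$ that are non-zero in the homology of $M_H$. Then there are $g\in\Gamma$ and an extension of $\nu$ to $H'=\langle H,g\rangle$ such that
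\begin{enumerate}
\item $H'=H*\langle g\rangle$ is admissible, and $wQ\cap Q=\emptyset$ for $w\in H'\setminus H$;
\item on $\mathcal B\times\mathcal B^*$, the form $\lk_{H'}$ has larger rank than $\lk_H$.
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Choice of $g$.} By Lemma \ref{l:flux} there are a vertical leaf $\xi$ and a horizontal leaf $\xi'$ with $b(\xi)\neq0$ and $b^*(\xi')\neq0$, such that $\zeta=e_+(\xi)$ and $\zeta'=e_-(\xi')$ are in the domain of discontinuity of $H$. Since $e_+$ takes uncountably many values on any horizontal segment, we may assume that $\zeta\notin H\zeta'$.

Choose rectangles $R_n$ whose vertical midlines exhaust $\xi$ and whose widths tend to $0$. Choose $R_n'$ similarly along $\xi'$. By Lemma \ref{l:span}, applied to the leading coefficients of $b(\xi)$ and $b^*(\xi')$, there are $g_n\in\Gamma$ such that $g_nR_n'$ crosses $R_n$ and
\begin{equation}\label{e:order}
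\langle b(\xi),\Ad(g_n)b^*(\xi')\rangle\text{ is non-zero, with order in $z$ independent of $n$.}
\end{equation}
Comparing widths shows that $\omega(g_n)\to\infty$. Fix $p\in\xi$ and $q\in\xi'$. The crossing provides points $p_n\to p$ with $g_n^{-1}p_n\to q$. The point $(p_n,\omega(g_n))$ is at bounded distance from $g_no$, so $g_no\to\zeta$ by Lemma \ref{l:floyd}. Likewise $g_n^{-1}o\to\zeta'$. Hence, on the closed ball, $g_n\to\zeta$ locally uniformly away from $\zeta'$, and $g_n^{-1}\to\zeta'$ locally uniformly away from $\zeta$.

Take closed half-space neighborhoods $D$ of $\zeta$ and $D'$ of $\zeta'$ whose $H$-translates are disjoint from one another and from $Q$. For large $n$, the Klein--Maskit combination theorem \cite[VII.E]{Maskit} shows that $H_n=\langle H,g_n\rangle$ equals $H*\langle g_n\rangle$, is geometrically finite with non-empty domain of discontinuity, and has no new conjugacy classes of parabolics. So $H_n$ is admissible. By ping-pong, $wQ\subset H(D\cup D')$ for $w\in H_n\setminus H$, which gives (1). Moreover $wQ$ meets $D$ only if the reduced word $w$ begins with $g_n$, and meets $D'$ only if it begins with $g_n^{-1}$.

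\emph{Only positive words contribute.} We claim that, for large $n$, no forward flow segment runs from $Q$ to $wQ$ if $w$ has a reduced expression $w_1g_n^{-1}w_2$. Suppose that this fails for infinitely many $n$. Translating by $w_1^{-1}$ gives forward segments from points $x_n\notin D'$ to points $y_n$ with $g_ny_n\notin D$. Then $g_nx_n\to\zeta$ and $y_n\to\zeta'$. So these segments and their images under $g_n$ have Euclidean diameters bounded below.

By Lemma \ref{l:floyd}, the height of $y_n$ is bounded below and that of $g_nx_n$ is bounded above. The segment therefore contains a point $u_n$ of height $-\omega(g_n)/2$. The same lemma gives $|u_n-x_n|\to0$ and $|g_nu_n-g_ny_n|\to0$. The first limit keeps $u_n$ away from $\zeta'$, so $g_nu_n\to\zeta$. The second then contradicts $g_ny_n\notin D$.

Extend $\nu$ by $\nu(g_n)=t^{-1}$. By the claim,
\begin{equation}\label{e:expansion}
\lk_{H_n}=\lk_H+tL_n+O(t^2),
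\end{equation}
where the values lie in $\C[t]((z))$ and $tL_n$ is the contribution of $Hg_nH$ to \eqref{e:lk}.

\emph{The linear term.} Writing the elements of $Hg_nH$ as $h^{-1}g_nh'$, we have
$$z^{-\omega(g_n)}L_n(b,b^*)=\sum_{h,h'\in H}\sum_{I,J}\epsilon(hI,g_nh'J)\,\langle h\cdot a_I,\Ad(g_n)(h'\cdot a_J^*)\rangle.$$
A non-zero term gives a forward flow segment from $hQ$ to $D$, and a backward one from $h'Q$ to $D'$. Its order in $z$ is at least $\omega(h')-\omega(h)$ minus a constant. By Lemma \ref{l:escape}(2), the series converges uniformly in $n$.

Now fix $h,h',I,J$. The image of $g_nh'J$ in $\cT$ converges to the point $\xi$, because $g_n$ contracts $\cT$ and $h'J$ is at bounded distance from $g_n^{-1}p_n$. So if $hI$ misses $\xi$, the term vanishes for large $n$. Symmetrically, it vanishes for large $n$ if $h'J$ misses $\xi'$. In the remaining case, for large $n$, $hI$ contains a full horizontal segment of $R_n$, while $g_nh'J$ contains a full vertical segment of $R_n$ and is higher. In all cases, for large $n$,
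$$\epsilon(hI,g_nh'J)=\pm(hI\cdot\xi)(h'J\cdot\xi'),$$
with a sign that depends only on $n$. Therefore
$$z^{-\omega(g_n)}L_n(b,b^*)\mp\langle b(\xi),\Ad(g_n)b^*(\xi')\rangle\longrightarrow0.$$
By \eqref{e:order}, $L_n(b,b^*)\neq0$ for large $n$. Fix such an $n$ and put $g=g_n$.

Take a maximal non-singular submatrix of $\lk_H$, and adjoin the row $b$ and the column $b^*$. By \eqref{e:expansion}, the corresponding minor of $\lk_{H_n}$ has non-zero linear term in $t$. It is thus a non-zero element of $\C[t]((z))$, and remains non-zero for some value $t\in\C^*$. This proves (2).
\end{proof}

\section{Finite Covers}\label{s:covers}

We now prove Theorem \ref{t:covers}. We may replace $M$ by a finite cover, so we assume that it fibers \cite{Agol,Wise} and keep the notation of Section \ref{s:linking}.

By Cooper and Futer \cite[Thm 1.2]{CooperFuter}, for any slope on a cusp there is an immersed cusped quasi-Fuchsian surface whose boundary curves are multiples of that slope. Let $\Sigma$ be such a surface for a boundary slope of the fiber. Then $\omega$ vanishes on its boundary curves $c_1,\dots,c_r$. By separability, after passing to another finite cover, we may assume that $\Sigma$ is properly embedded and two-sided. The class $\omega$ is non-zero on $\pi_1\Sigma$, since otherwise $\Sigma$ would be homotopic to a finite cover of the fiber.

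Apply the combination theorem of Mart\'inez-Pedroza \cite[Thm 1.1]{MP} once for each boundary curve. It says that amalgamating along $\langle c_i\rangle$ with a rank two peripheral subgroup, whose elements outside $\langle c_i\rangle$ are long enough, gives a geometrically finite subgroup of $\Gamma$ with no further parabolics. We obtain an admissible group $H_0$ for which $\Sigma$ lifts to $M_{H_0}$, the curves $c_i$ lie on distinct boundary tori $P_i$, and a regular neighborhood $W$ of $\Sigma\cup P_1\cup\dots\cup P_r$ is homotopy equivalent to $M_{H_0}$.

We consider only subgroups $H\supset H_0$ such that $W$ embeds in $M_H$, and characters $\nu$ that are trivial on $H_0$. The tori $P_i$ have no homology with coefficients in $E$ or $E^*$. So, with either coefficients,
\begin{equation}\label{e:W}
H_1(W)\cong H_1(\Sigma,\partial\Sigma).
\end{equation}

For $\lambda\in\K^*$, let $E_\lambda$ be obtained by cutting $E$ along $\Sigma$ and regluing $a$ on the positive side to $\lambda a$ on the negative side. It is again $V$ twisted by a scalar character. Choose for $\lambda$ the power of $z$ that makes this character trivial on $P_1$. Then $\lambda\neq1$, because $\omega\neq0$ on $P_1$. Let $k_0\geq1$ be the number of $P_i$ on which the character is trivial, so that $k_0=\sum_i\dim H^0(P_i;E_\lambda)$.

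Push a spine of $\Sigma$ off to both sides, and let $U$ be a thin neighborhood of the two copies. For $\beta\in H_1(\Sigma;E)$, with push-offs $\beta^\pm$, choose a staircase cycle $b_\beta$ that represents $\beta^+-\lambda\beta^-$ in $U$ and depends linearly on $\beta$. These cycles form a space $\mathcal B$. Represent a basis of $H_1(W;E^*)$ by cycles on $\Sigma\cup\bigcup P_i$, and perturb them to staircase cycles in general position, staying away from $U$. Let $\mathcal B^*$ be their span. The form $\lk_H$ on $\mathcal B\times\mathcal B^*$ is our Seifert matrix.

By \eqref{e:W} and Poincar\'e duality on $\Sigma$, this matrix is square. Together with \eqref{e:bounds}, they also give
\begin{equation}\label{e:criterion}
\text{if }b_\beta=\partial x,\text{ then}\quad\lk_H(b_\beta,\mathcal B^*)=0\iff[x\cap\Sigma]=0\text{ in }H_1(\Sigma;E).
\end{equation}

\begin{lemma}\label{l:nullity}
There are an admissible group $H=H_0*F$, with $F$ free, and a character $\nu$ as above, for which $\lk_H$ has nullity at most $k_0$.
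\end{lemma}

\begin{proof}
We first find the classes in the left kernel that come from $\partial\Sigma$. The map $H_1(\partial\Sigma;E)\to H_1(\Sigma;E)$ is injective, because $H_2(\Sigma,\partial\Sigma;E)\cong H^0(\Sigma;E)=0$. Let $\beta=\sum c_i\otimes a_i$, with $a_i$ fixed by $c_i$.

The curves $c_i^\pm$ cut a torus parallel to $P_i$ into a short annulus that crosses $\Sigma$ and a long annulus that does not. Let $\mu_i$ be parallel transport in $E$ along the long annulus, from $c_i^+$ to $c_i^-$. Give the short and long annuli the coefficients
$$a_i'=(\mu_i-1)^{-1}(\mu_i-\lambda)a_i\qquad\text{and}\qquad a_i'-a_i.$$
The resulting chain has boundary $\beta^+-\lambda\beta^-$, and it meets $\Sigma$ in $\sum c_i\otimes a_i'$. By \eqref{e:criterion}, $b_\beta$ is in the left kernel exactly when $\mu_ia_i=\lambda a_i$ for all $i$, that is, when $a_i\in H^0(P_i;E_\lambda)$. Such $\beta$ form a space of dimension $k_0$.

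Now let $H=H_0*F$ be admissible, and suppose that the nullity exceeds $k_0$. The left kernel then contains some $b_\beta$ for which $\beta$ does not come from $\partial\Sigma$. As $H_0$ is a free factor, $H_1(W)$ injects into $H_1(M_H)$ for both local systems. The cycle $b_\beta$ is homologous to $(1-\lambda)\beta$, so by \eqref{e:W} it is non-zero in $H_1(M_H;E)$. The right kernel is also non-zero, and every non-zero element of $\mathcal B^*$ is non-zero in $H_1(M_H;E^*)$.

Proposition \ref{p:rank}, with $Q$ large enough to project onto $W$, adds a generator to $F$ and lowers the nullity. Starting from $H_0$, we finish in finitely many steps.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:covers}]
Take $H$ and $\nu$ from Lemma \ref{l:nullity}. A finite index subgroup of $\Gamma$ retracts onto $H$, and we extend $\nu$ by this retraction. Inside that subgroup choose decreasing finite index subgroups $\Gamma_j$ with intersection $H$. By \eqref{e:lk}, $\lk_{\Gamma_j}\to\lk_H$. So for some $j$, $W$ embeds in the finite cover $M'=M_{\Gamma_j}$ and $\lk_{\Gamma_j}$ has nullity at most $k_0$.

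The monodromy of $M'$ acts on the homology of its fiber, with coefficients in $E$, by a non-zero power of $z$ times a complex matrix. It does not have $1$ as an eigenvalue, so the Wang sequence gives $H_*(M';E)=0$. Let $M''$ be $M'$ cut along $\Sigma$. Since $H_2(\Sigma;E)=0$, the Mayer--Vietoris sequence for $E$ gives $H_2(M'';E)=0$. The sequence for $E_\lambda$ then gives
$$H_2(M';E_\lambda)\cong\{\beta\in H_1(\Sigma;E)\mid\beta^+-\lambda\beta^-=0\text{ in }H_1(M'';E)\}.$$
For such $\beta$, the cycle $b_\beta$ bounds a chain disjoint from $\Sigma$, so it is in the left kernel by \eqref{e:criterion}. Hence
\begin{equation}\label{e:bound}
\dim_\K H_2(M';E_\lambda)\leq k_0.
\end{equation}

The scalar character of $E_\lambda$ has the form $z^{\eta}\nu$ with $\eta\in H^1(M';\Z)$. Here $\eta\neq0$, since $\eta=-\omega$ on $\pi_1\Sigma$. Let $A$ be the image of $\pi_1M'$ in $\Z\times H_1(F;\Z)$ under $\eta$ and the retraction. It is a non-trivial free abelian group, the character factors through it, and $k_0$ of the boundary tori of $M'$ map trivially to it.

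The boundary matrices of $M'$ with coefficients in $\vv\otimes\C[A]$ have entries in $\C[A]$, and a minor that is non-zero at a $\K$-valued character is a non-zero Laurent polynomial. So \eqref{e:bound} implies that $\dim H_2(M';\vv\otimes\chi)\leq k_0$ for all $\chi$ in a non-empty Zariski open subset of ${\rm Hom}(A,\C^*)$. Choose a surjection $\phi:A\to\Z$ whose one-parameter group of characters $t^\phi$ meets this set. Then $\dim H_2(M';\vv\otimes t^\phi)\leq k_0$ for all but finitely many $t\in\C^*$.

Let $M_n$ be the $n$-fold cyclic cover of $M'$ defined by $\phi$. It has at least $nk_0$ cusps. By \eqref{e:dims}, there is a constant $C$, independent of $n$, with
$$k(M_n)+m(M_n)=\dim H_2(M_n;\vv)=\sum_{t^n=1}\dim H_2(M';\vv\otimes t^\phi)\leq nk_0+C.$$
Therefore $k(M_n)\to\infty$ and $m(M_n)\leq C$.
\end{proof}

Corollary \ref{c:virtual} follows by applying Theorem \ref{t:local} to $M_n$ for large $n$.

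\end{document}
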